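\documentclass[reqno,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\nabla}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}

\title{Compactness and neck pinching for minimal hypersurfaces\\ under nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the compactness theorems of Choi-Schoen and Sharp extend from positive to nonnegative Ricci curvature. Closed embedded minimal hypersurfaces of bounded area and index satisfy a uniform curvature estimate if the ambient dimension is $3$, $4$ or $6$. The estimate fails in dimensions $5$ and $7$, even in convex hypersurfaces of Euclidean space. More generally, multiplicity caused by pinching necks occurs precisely in the odd ambient dimensions from five onwards. In dimension three the index bound may be replaced by a genus bound, but the area bound is then necessary: we find embedded minimal spheres of unbounded area in a real-analytic convex three-sphere.
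\end{abstract}

\section{Introduction and main results}

In this article, we study sequences of closed embedded minimal hypersurfaces in a closed Riemannian manifold $(N^{n+1},g)$ with $\Ric_N\geq0$. When $\Ric_N>0$ their behaviour is well understood. For $n=2$, a genus bound gives an area bound by Choi-Wang \cite{CW} and smooth compactness by Choi-Schoen \cite{CS}. For $2\leq n\leq6$, Sharp \cite{Sh} proved smooth compactness under bounds on area and Morse index, and Dey \cite{D} extended the theory to higher dimensions, where limits may be singular. The key point is that a limit with multiplicity carries a positive solution of the Jacobi equation, which positive Ricci curvature forbids.

How far positivity can be relaxed was asked by Hsieh-Wang \cite{HW}, who studied minimal tori in $S^2\times S^1$. If we only assume $\Ric_N\geq0$, then $N$ may contain a stable, totally geodesic hypersurface. The argument above no longer prevents a sequence from converging to several copies of it, joined by shrinking necks. The closest result known to us is due to Wang-Zhou \cite{WZ}. On certain long convex hypersurfaces of revolution, they rule this out for minimal hypersurfaces of index at most two and area at most twice that of the equator, by comparing the size of a neck with the distance to the equator.

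Our purpose is to settle the question for every metric with $\Ric_N\geq0$ and for arbitrary bounds on area and index. The answer depends on the parity of the dimension.

We first fix some notation. All metrics are smooth and $n\geq2$. The index of a minimal hypersurface $M$, with second fundamental form $A$, is the number of negative eigenvalues of its second variation form. We let $\M(\Lambda,I)$ be the set of smooth, closed, connected, embedded minimal hypersurfaces $M\subset N$ with $\h^n(M)\leq\Lambda$ and $index(M)\leq I$. Any sequence in this set has a subsequence converging as varifolds to $mM$, where $m\in\mathbb{N}$ and $M$ is smooth if $n\leq6$ (see Proposition \ref{comp}). Our main result is the following.

\begin{theorem}\label{main}
Let $N^{n+1}$ be closed with $\Ric_N\geq0$, and suppose that $n=2$ or that $n$ is odd. If $\{M_k\}\subset\M(\Lambda,I)$ converges to $mM$, then one of the following holds.
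\begin{enumerate}
\item We have $m=1$.
\item We have $m=2$, the limit $M$ is smooth, one-sided and totally geodesic, and for all large $k$ the hypersurface $M_k$ is the totally geodesic boundary of a tubular neighbourhood of $M$.
\end{enumerate}
\end{theorem}

The second alternative involves no concentration of curvature, and it already occurs in $(S^n\times S^1)/\mathbb{Z}_2$. In the dimensions where limits are smooth we obtain a curvature estimate.

\begin{cor}\label{curv}
Let $N^{n+1}$ be closed with $\Ric_N\geq0$ and $n\in\{2,3,5\}$. Then there exists $C=C(N,\Lambda,I)$ such that $\sup_M|A|\leq C$ for all $M\in\M(\Lambda,I)$.
\end{cor}

In every dimension not covered by Theorem \ref{main} its conclusion is false, even under nonnegative sectional curvature. In particular, Corollary \ref{curv} fails for $n=4$ and $n=6$.

\begin{theorem}\label{ex}
For each even $n\geq4$ there is a smooth closed convex hypersurface $N^{n+1}\subset\R^{n+2}$ containing embedded minimal $n$-spheres $M_k$ of uniformly bounded area and index such that $\sup_{M_k}|A|\to\infty$. The $M_k$ converge with multiplicity two to a two-sided totally geodesic $n$-sphere.
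\end{theorem}

We now return to the setting of Choi-Schoen.

\begin{cor}\label{three}
Let $N^3$ be closed with $\Ric_N\geq0$. Closed connected embedded minimal surfaces of bounded genus and bounded area have uniformly bounded second fundamental form. If $N$ also has positive scalar curvature, the same is true under an index bound alone.
\end{cor}

One might hope to drop the area bound when $N$ has no region isometric to a product. Our last result shows that this is impossible, even if the curvature degenerates only along one surface.

\begin{theorem}\label{spheres}
The real-analytic convex hypersurface
\[
N=\{x_1^2+x_2^2+x_3^2+x_4^4=1\}\subset\R^4,
\]
which has positive sectional curvature away from $\{x_4=0\}$, contains embedded minimal two-spheres of arbitrarily large area.
\end{theorem}

\begin{remark}
Colding-De Lellis \cite{CD} constructed minimal spheres of unbounded area in positive scalar curvature. Theirs accumulate on a strictly stable sphere, which requires some negative Ricci curvature. Bettiol-Piccione \cite{BP} used rotational symmetry to find arbitrarily many minimal spheres in ellipsoids as these become longer. In Theorem \ref{spheres} the convex metric is fixed.
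\end{remark}

Let us explain where the parity comes from. Near a limit with multiplicity there is a foliation by hypersurfaces of constant mean curvature $H(t)$. Since $\Ric_N\geq0$, the function $H$ is monotone, so its order of vanishing $p$ at $t=0$ is odd or infinite. Suppose that a connected minimal hypersurface other than a leaf has small height $h$ over the limit. Its sheets are pushed apart by a force of size $h^p$, which the necks must balance. Connectedness and the area bound show that the necks pull with force at least $ch^{n-1}$ if $n\geq3$, and at least $ch^2$ if $n=2$. The index bound shows that they pull with force at most $Ch^{n-1}$. This excludes $n=2$ and otherwise forces $p=n-1$. We carry this out in Sections \ref{limits}--\ref{necks}. In Section \ref{examples} we show that the balance can be achieved when $n\geq4$ is even, and Section \ref{last} contains the remaining proofs.

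\section{Limits with multiplicity}\label{limits}

We begin by recalling two known results. The first is the general compactness theorem.

\begin{prop}[{\cite[Theorem 2.3]{Sh}, \cite[Theorem 1.3 and Remark 6.1]{D}}]\label{comp}
Let $\{M_k\}\subset\M(\Lambda,I)$. A subsequence converges as varifolds to $mM$, and in Hausdorff distance to $M$. Here $\reg M$ is connected, and $\sing M$ is empty if $n\leq6$ and has dimension at most $n-7$ otherwise. There is a finite set $\mathcal{Y}$ such that the convergence is smooth and graphical, with $m$ sheets, on compact subsets of $\reg M\setminus\mathcal{Y}$. If $n\leq6$ and $m=1$, the convergence is smooth everywhere.
\end{prop}

The second is the curvature estimate contained in the sheeting theorem of Schoen-Simon. The area ratio bound which it requires follows from the monotonicity formula.

\begin{prop}[{\cite[Theorem 1]{SS}}]\label{ss}
There are $\delta_0,C>0$, depending on $N$ and $\Lambda$, with the following property. Let $M\subset N$ be closed, embedded and minimal with $\h^n(M)\leq\Lambda$, and let $x\in M$ and $r<\delta_0$. Suppose that $M\cap B_r(x)$ is stable and, in normal coordinates at $x$, lies within distance $\delta_0r$ of a hyperplane. Then $|A|\leq C/r$ on $M\cap B_{r/8}(x)$.
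\end{prop}

From now until the end of Section \ref{necks} we assume that $\Ric_N\geq0$.

\begin{lemma}\label{limit}
If $m\geq2$ in Proposition \ref{comp}, then $M$ is smooth and totally geodesic, and $\Ric_N(\nu,\nu)=0$ for its unit normals $\nu$.
\end{lemma}

\begin{proof}
Put $q=|A|^2+\Ric_N(\nu,\nu)\geq0$. The distance between the two outermost sheets of $M_k$ is a positive function which does not depend on a choice of normal. As in \cite[Claim 5]{Sh}, after normalisation it subconverges to a positive solution of $\Delta w+qw=0$ on $\reg M\setminus\mathcal{Y}$. Testing this equation with $\varphi^2/w$ gives $\int q\varphi^2\leq\int|\D\varphi|^2$ for all $\varphi$ compactly supported in this set. The set $\mathcal{Y}\cup\sing M$ is finite if $n=2$ and $\h^{n-2}$-null otherwise. The usual cut-off functions therefore allow $\varphi\to1$ with $\int|\D\varphi|^2\to0$, and so $q\equiv0$.

It remains to prove smoothness when $n\geq7$. Fix $r$ smaller than the convexity radius of $N$. For $x\in\reg M$, almost every geodesic of length $r$ leaving $x$ tangentially to $M$ avoids $\sing M$, since $\h^{n-1}(\sing M)=0$. These geodesics stay in $M$ because $A=0$. Hence the closed set $M$ contains the disc $\exp_x(T_xM\cap B_r)$, and this disc is totally geodesic. Taking limits, such a disc is centred at every point of $M$.

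Now fix $x_0\in M$ and consider the discs centred in $B_{r/4}(x_0)$, intersected with $B_{r/2}(x_0)$. Two of them cannot meet transversally, as this would give a singular set of dimension $n-1$. If they are tangent somewhere, they coincide. So distinct ones are disjoint, and by the area bound there are finitely many. Thus $M$ is smooth at $x_0$.
\end{proof}

If $M$ is two-sided we put $\Sigma=M$. Otherwise we pass to the double cover of a tubular neighbourhood in which $M$ lifts to a connected two-sided hypersurface $\Sigma$. The following type of foliation is familiar from rigidity theory, see \cite{ACG,BBN}.

\begin{lemma}\label{fol}
Let $\Sigma$ be closed, connected, two-sided and totally geodesic with $\Ric_N(\nu,\nu)=0$. A neighbourhood $U$ of $\Sigma$ is foliated by the level sets $\Sigma_t$ of a smooth function $t$, with $\Sigma_0=\Sigma$ and $|\D t|=1$ on $\Sigma$, such that the following hold.
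\begin{enumerate}
\item Each $\Sigma_t$ has constant mean curvature $H(t)=\dv\nu$, where $\nu=\D t/|\D t|$.
\item The function $H$ is smooth and nonincreasing. Its order of vanishing $p$ at $0$ is either infinite or an odd integer $p\geq3$.
\item Every minimal leaf is totally geodesic and at constant distance from $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Jacobi operator of $\Sigma$ is the Laplacian, and $(u,c)\mapsto(-\Delta u-c,\int_\Sigma u)$ is an isomorphism $C^{2,\alpha}\times\R\to C^{0,\alpha}\times\R$. The implicit function theorem gives a smooth family of normal graphs $u_t$, with average $t$ and constant mean curvature $H(t)$, such that $u_0=0$ and $\partial_tu_t|_{t=0}=1$. These graphs foliate a neighbourhood of $\Sigma$. Their normal speed $\phi=1/|\D t|$ satisfies
\begin{equation}\label{Hprime}
H'(t)=-\Delta_{\Sigma_t}\phi-\big(|A_{\Sigma_t}|^2+\Ric_N(\nu,\nu)\big)\phi .
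\end{equation}
Integrating over $\Sigma_t$ gives $H'\leq0$ and $H'(0)=0$. A monotone function cannot vanish to finite even order, so the second statement follows.

If $H(t_0)=0$, then $H$ vanishes between $0$ and $t_0$. By \eqref{Hprime}, the leaves in this range are totally geodesic and $\phi$ is constant on each of them. This proves the third statement.
\end{proof}

\section{Energy estimates for the height function}\label{energy}

We work in the neighbourhood $U$ of Lemma \ref{fol}, shrunk so that $\frac12\leq\phi\leq2$. Constants may depend on $U$ and on an area bound $\Lambda$. No assumption on the index is made in this section. On a hypersurface $S\subset U$, the symbol $\D$ denotes the tangential gradient.

\begin{lemma}\label{eqn}
On any minimal hypersurface $S\subset U$ we have
\begin{equation}\label{pde}
\dv_S(\phi^2\D t)=\phi H(t)+E,\qquad |E|\leq C|\D t|^2.
\end{equation}
\end{lemma}

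\begin{proof}
The vector field $Y=\phi\nu$ has tangential part $\phi^2\D t$. Since $S$ is minimal, the left hand side equals $\dv_SY=\dv_NY-\langle\D^N_\xi Y,\xi\rangle$, where $\xi$ is a unit normal of $S$. Write $\xi=\cos\theta\,\nu+\sin\theta\,e$ with $e$ a unit vector tangent to the leaf. We have $\dv_NY=\phi H+\nu(\phi)$. Moreover $\D^N_\nu\nu=-\D^{\Sigma_t}\log\phi$, so the mixed terms cancel:
\[
\langle\D^N_\nu Y,e\rangle+\langle\D^N_eY,\nu\rangle=-e(\phi)+e(\phi)=0.
\]
Therefore $\dv_SY=\phi H+\sin^2\theta\,\big(\nu(\phi)-\phi\langle\D^N_e\nu,e\rangle\big)$. Finally $|\sin\theta|=\phi|\D t|$.
\end{proof}

\begin{lemma}\label{meets}
Let $S\subset U$ be closed, connected and minimal with $\max_S|t|$ sufficiently small. Then $S$ is a leaf or $S$ meets $\Sigma$.
\end{lemma}

\begin{proof}
Suppose, say, that $t>0$ on $S$, and let $h=\max_St$. Then $H(t)\leq0$ on $S$. Multiplying \eqref{pde} by $h-t\geq0$ and integrating gives $\int\phi^2|\D t|^2\leq Ch\int|\D t|^2$. For small $h$ it follows that $t$ is constant.
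\end{proof}

The next estimate is the lower bound on the pull of the necks. We allow a boundary for use in Section \ref{last}.

\begin{prop}\label{en}
Let $S\subset U$ be a compact connected minimal hypersurface with $\h^n(S)\leq\Lambda$. Suppose that $S$ meets $\Sigma$ and that its boundary, possibly empty, lies in $\Sigma$. If $h=\max_S|t|>0$ is sufficiently small, then
\begin{equation}\label{twosided}
c\,h^{\max\{n,3\}}\leq\int_S|\D t|^2\leq Ch\max_{|s|\leq h}|H(s)| .
\end{equation}
In particular, such hypersurfaces can exist with $h$ arbitrarily small only if $n\geq4$ and $p\leq n-1$.
\end{prop}

\begin{proof}
Multiplying \eqref{pde} by $t$, which vanishes on $\partial S$, we obtain
\[
\int_S\phi^2|\D t|^2\leq\int_S\phi\,|tH(t)|+Ch\int_S|\D t|^2 .
\]
Absorbing the last term gives the upper bound.

For the lower bound, set $q=\frac{2n}{n-2}$ if $n\geq3$ and $q=4$ if $n=2$. After immersing $U$ isometrically in a Euclidean space, $S$ has bounded mean curvature. The Michael-Simon inequality \cite{MS} then gives
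\[
\|v\|_{L^q(S)}^2\leq C\int_S\big(|\D v|^2+v^2\big)
\]
for Lipschitz $v$ vanishing on $\partial S$. By H\"older's inequality there is $a_0>0$ such that the term $v^2$ can be absorbed whenever $\h^n(\{v\neq0\})\leq a_0$.

By connectedness we may assume that $t(S)\supset[0,h]$, the case $[-h,0]$ being identical. Fix an integer $J>\Lambda/a_0$ and divide $(0,h)$ into $J$ intervals of length $2r=h/J$. One of these open intervals, with midpoint $t_0$ say, has preimage in $S$ of area at most $a_0$. Let $v=(1-|t-t_0|/r)_+$ and pick $x\in S$ with $t(x)=t_0$. The ball $B_{r/4}(x)$ avoids $\partial S$, and $v\geq\frac12$ in it. By the monotonicity formula, $\h^n(S\cap B_{r/4}(x))\geq cr^n$. Hence
\[
c\,r^{2n/q}\leq\|v\|_{L^q}^2\leq C\int_S|\D v|^2\leq Cr^{-2}\int_S|\D t|^2 .
\]
Since $2+2n/q=\max\{n,3\}$, this is the lower bound.

If $h$ can be arbitrarily small, \eqref{twosided} shows that $p+1\leq\max\{n,3\}$. As $p\geq3$, the last statement follows.
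\end{proof}

\section{The neck analysis}\label{necks}

Let $\{M_k\}\subset\M(\Lambda,I)$ converge to $mM$ with $m\geq2$, as in Proposition \ref{comp}. Let $\Sigma$ and $U$ be as in Section \ref{limits}. For large $k$ we let $S_k\subset U$ be $M_k$ itself or, in the one-sided case, a component of its lift. Then $\h^n(S_k)\leq2\Lambda$ and $h_k:=\max_{S_k}|t|\to0$.

\begin{prop}\label{order}
If infinitely many $S_k$ are not leaves, then $n\geq4$ and $p=n-1$. In particular, $n$ is even.
\end{prop}

To prove this, we use the index to confine the necks to boundedly many small balls, outside of which the hypersurface is graphical. This technique comes from the bubbling analyses of Buzano-Sharp \cite{BS} and Chodosh-Ketover-Maximo \cite{CKM}. We only need it at the single scale $h_k$.

\begin{proof}
Pass to a subsequence containing no leaves. By Lemma \ref{meets} and Proposition \ref{en} we have $n\geq4$ and $p\leq n-1$. Thus $H(t)=-at^p+O(|t|^{p+1})$ with $a>0$, and
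\begin{equation}\label{small}
\int_{S_k}|\D t|^2\leq Ch_k^{p+1}.
\end{equation}
We must show that $p\geq n-1$.

Let $\pi:U\to\Sigma$ be the nearest point projection. For small $\delta>0$, let $\Omega_\delta$ be the connected domain obtained from $\Sigma$ by removing the $\delta$-balls about the points lying over $\mathcal{Y}$. After passing to a subsequence, there is $\ell\geq1$ such that for each $\delta$ and all large $k$ the part of $S_k$ over $\Omega_\delta$ consists of graphs $t=u_k^i$, with $u_k^1>\dots>u_k^\ell$ and $u_k^i\to0$ in $C^1$. By monotonicity, the rest of $S_k$ has area at most $C\delta^n$ for large $k$.

\medskip
\textbf{Claim 1:} Along a subsequence there are constants $c_1,\dots,c_\ell$, not all zero, such that $u_k^i/h_k\to c_i$ in $L^2(\Omega_\delta)$ for every small $\delta$.

\begin{proof}[Proof of Claim 1]
The functions $u_k^i/h_k$ are bounded by $1$, and by \eqref{small} their gradients tend to zero in $L^2(\Omega_\delta)$. The Poincar\'e inequality and a diagonal argument give the constants $c_i$. They are independent of $\delta$ because the domains are nested.

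From \eqref{pde} we have $|\Delta_{S_k}t|\leq C(|t|+|\D t|)$, and so $\Delta_{S_k}t^2\geq-Ct^2$. The mean value inequality \cite{MS} yields $h_k^2\leq C\int_{S_k}t^2$. Dividing by $h_k^2$ and letting $k\to\infty$ gives
\[
1\leq C\Big(\sum_ic_i^2+\delta^n\Big).
\]
As $\delta$ is arbitrary, some $c_i$ is nonzero.
\end{proof}

\textbf{Claim 2:} There is a constant $R$ such that, with $r_k=Rh_k$ and $k$ large, the following holds. There is a set $Z_k\subset\Sigma$ of at most $2I$ points such that, over each component of $W_k=\{x\in\Sigma\mid\dist(x,Z_k)>4r_k\}$, the hypersurface $S_k$ is a finite union of disjoint graphs.

\begin{proof}[Proof of Claim 2]
Choose a maximal family of disjoint balls of radius $r_k$, centred on $M_k$, in each of which $M_k$ is unstable. There are at most $I$ of them. Let $Z_k$ be the projection to $\Sigma$ of their centres, or of the lifts of their centres.

Let $y\in S_k$ with $\pi(y)\in W_k$. Then $y$ is at distance at least $2r_k$ from these centres, so by maximality $S_k$ is stable in $B_{r_k}(y)$. In normal coordinates, $S_k\cap B_{r_k}(y)$ lies within $C(h_k+r_k^2)$ of the tangent plane of the leaf through $y$. For $R$ and then $k$ large, Proposition \ref{ss} gives $|A|\leq C/r_k$ on $S_k\cap B_{r_k/8}(y)$.

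Along a unit speed geodesic of $S_k$ of length $r_k/\sqrt R$ starting at $y$, we thus have $|t|\leq h_k$ and $|t''|\leq C/r_k$. It follows that $|\D t|(y)\leq C/\sqrt R$. Fixing $R$ large, $S_k$ is transverse to the fibres of $\pi$ over $W_k$. Hence $\pi$ restricts to a finite covering over each component of $W_k$. Since $S_k$ is embedded, the points of each fibre are ordered by height, and so the covering is trivial.
\end{proof}

Fix $i$ with $c_i\neq0$. Let $S_k^i\subset S_k\cap\pi^{-1}(W_k)$ be the union, over the components of $W_k$, of the $i$-th graph from the top whenever it exists. It agrees with the graph of $u_k^i$ over $\Omega_\delta\cap W_k$. Let $\chi_k:\Sigma\to[0,1]$ vanish within distance $5r_k$ of $Z_k$, equal $1$ beyond distance $6r_k$, and satisfy $|\D\chi_k|\leq1/r_k$. Define a Lipschitz function on $S_k$ by setting $f_k=\chi_k\circ\pi$ on $S_k^i$ and $f_k=0$ elsewhere.

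The gradient of $f_k$ is supported in a set of area at most $Cr_k^n$. Testing \eqref{pde} with $f_k$ and using \eqref{small}, we find
\begin{equation}\label{flux}
\Big|\int_{S_k}f_k\phi H(t)\Big|\leq C\int_{S_k}|\D f_k|+C\int_{S_k}|\D t|^2\leq Ch_k^{n-1}+Ch_k^{p+1}.
\end{equation}
On the other hand, $h_k^{-p}f_k\phi H(t)$ is uniformly bounded and $\phi\to1$ uniformly on $S_k$. Applying Claim 1 and then letting $\delta\to0$ gives
\[
\lim_{k\to\infty}h_k^{-p}\int_{S_k}f_k\phi H(t)=-a\,c_i^p\,\h^n(\Sigma)\neq0 .
\]
Together with \eqref{flux}, this shows that $h_k^p\leq Ch_k^{n-1}$ for large $k$. Hence $p\geq n-1$. Since $p$ is odd, $n$ is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $m\geq2$. By Proposition \ref{order}, applied to arbitrary subsequences, $S_k$ is a leaf for all large $k$. If $M$ were two-sided, the $M_k$ would be leaves and we would have $m=1$. So $M$ is one-sided, and $M_k\neq M$ for large $k$. By Lemma \ref{fol}, $S_k$ is totally geodesic and at constant positive distance from $\Sigma$. Its projection $M_k$ is therefore the boundary of a tubular neighbourhood of $M$, and $m=2$.
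\end{proof}

\section{Pinching necks in even dimensions}\label{examples}

In this section we prove Theorem \ref{ex}. Throughout, $n\geq4$ is even. We use a metric which is flat near two axes, so that the neck can be an exact catenoid. The metric contains a free function $\psi$, which we choose so that infinitely many catenoids close up.

\medskip
\textbf{The ambient manifold.} Fix a smooth closed convex hypersurface of revolution $\Gamma\subset\R^{n+1}$ which is flat near both poles, with outer normal $\mathbf{n}$. Parametrise its profile by arclength $r\in[0,r_3]$, and let $\rho(r)$ be the distance to the axis. Its principal curvatures are $\kappa(r)\geq0$ and, with multiplicity $n-1$, $\mu(r)\geq0$. There are $0<r_1<r_2<r_3$ such that both vanish outside $[r_1,r_2]$. In particular $\rho(r)=r$ on $[0,r_1]$.

Let $\psi$ be a smooth even function with $\psi(0)=0$, and put $z(\tau)=\int_0^\tau\sqrt{1-\psi'^2}$ for small $\tau$. The embedding
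\begin{equation}\label{emb}
(x,\tau)\mapsto\big(x-\psi(\tau)\mathbf{n}(x),\,z(\tau)\big)\in\R^{n+2}
\end{equation}
induces on $\Gamma\times(-\tau_0,\tau_0)$ the metric
\[
g_\psi=d\tau^2+(1-\psi\kappa)^2dr^2+(1-\psi\mu)^2\rho^2g_{S^{n-1}}.
\]
This is Euclidean on $\{r\leq r_1\}$ and on $\{r\geq r_2\}$, and $\tau\mapsto-\tau$ is an isometry.

\begin{lemma}\label{close}
If $\psi''\geq0$ near $0$, then for $\tau_0$ small the image of \eqref{emb} lies in a smooth closed convex hypersurface $N$.
\end{lemma}

\begin{proof}
The even function $\Psi=\psi\circ z^{-1}$ is convex near $0$, since its derivative is $\psi'/\sqrt{1-\psi'^2}$. Extend its germ to a smooth even convex function on $\R$ tending to infinity. The signed distance $d$ from $\Gamma$, negative inside, is convex on $\R^{n+1}$ and smooth on $\{d>-3\delta\}$ for some $\delta>0$. Choose $\vartheta$ smooth, convex and nondecreasing, constant on $(-\infty,-2\delta]$ and equal to the identity on $[-\delta,\infty)$. Then $\vartheta(d(x))+\Psi(z)$ is smooth, convex and proper, and its minimum is negative. Its zero set is the required $N$.
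\end{proof}

\textbf{The matching problem.} Up to a constant factor, a rotational graph $\tau=u(r)$ has area $\int w\sqrt{\alpha^2+u'^2}\,dr$. Here
\[
\alpha(r,\sigma)=1-\sigma\kappa(r),\qquad w(r,\sigma)=\big((1-\sigma\mu(r))\rho(r)\big)^{n-1},
\]
both evaluated at $\sigma=\psi(u)$. Introduce the momentum $P=wu'/\sqrt{\alpha^2+u'^2}$ and the function $B(r,\sigma,P)=\alpha\sqrt{w^2-P^2}$. The graph is minimal exactly when
\begin{equation}\label{ode}
u'=-B_P(r,\psi(u),P),\qquad P'=\psi'(u)\,B_\sigma(r,\psi(u),P).
\end{equation}
We note that
\[
\gamma:=-\int_{r_1}^{r_2}B_\sigma(r,0,0)\,dr=\int_{r_1}^{r_2}\big(\kappa+(n-1)\mu\big)\rho^{n-1}\,dr>0 .
\]

On $[r_2,r_3]$ we take the flat disc $u\equiv s$, $P\equiv0$. For small $|s|$ this solution continues backwards over $[r_1,r_2]$, where \eqref{ode} is a regular system. The values $U_\psi(s)=u(r_1)$ and $F_\psi(s)=P(r_1)$ are smooth odd functions of $s$.

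In the flat region $\{r\leq r_1\}$, the upper half of the catenoid with waist $\{r=\eps,\ \tau=0\}$ is the graph of
\[
u_\eps(r)=\int_\eps^r\frac{\eps^{n-1}\,dy}{\sqrt{y^{2n-2}-\eps^{2n-2}}},\qquad\text{with } P\equiv\eps^{n-1}.
\]
With $T=\int_1^\infty(y^{2n-2}-1)^{-1/2}\,dy<\infty$, its height at $r_1$ is
\[
\Theta(\eps)=T\eps-\int_{r_1}^\infty\frac{\eps^{n-1}\,dy}{\sqrt{y^{2n-2}-\eps^{2n-2}}}.
\]
\emph{Since $n$ is even}, the right hand side is an odd analytic function of $\eps\in(-r_1,r_1)$, and $\Theta'(0)=T$. The momentum as a function of the height,
\[
G(u):=\big(\Theta^{-1}(u)\big)^{n-1}=T^{1-n}u^{n-1}+O(|u|^{n+1}),
\]
is therefore smooth and odd near $0$. We define the smooth odd function
\[
D_\psi(s)=F_\psi(s)-G(U_\psi(s)).
\]
If $D_\psi(s)=0$ and $U_\psi(s)>0$, then by uniqueness for \eqref{ode} our solution continues as the half catenoid with $\eps=\Theta^{-1}(U_\psi(s))$.

The dependence on $\psi$ is controlled by the following lemma. Let $\mathcal{P}_L$ be the set of smooth even functions on $[-1,1]$ with $\psi(0)=0$ and $|\psi''(\tau)|\leq L\tau^2$, and write $J_s=[s-s^2,s+s^2]$.

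\begin{lemma}\label{compare}
Given $L$, there are $s_0,C>0$ such that the following holds for $0<s<s_0$ and $\psi,\tilde\psi\in\mathcal{P}_L$. The solution above satisfies $|u-s|+|P|\leq Cs^3$ on $[r_1,r_2]$, and with $\eta=\tilde\psi-\psi$ we have
\begin{equation}\label{diff}
\big|D_{\tilde\psi}(s)-D_\psi(s)-\gamma\,\eta'(s)\big|\leq Cs^2\|\eta\|_{C^2(J_s)}.
\end{equation}
\end{lemma}

\begin{proof}
As long as $|u|\leq2s$ and $|P|\leq s$, the system \eqref{ode} gives $|P'|\leq Cs^3$ and $|u'|\leq C|P|$. This proves the first estimate. In particular, the solutions $u,\tilde u$ for $\psi,\tilde\psi$ take values in $J_s$.

Let $e=\|\eta\|_{C^2(J_s)}$. On $J_s\times[-s,s]$ the two systems are uniformly Lipschitz and differ by at most $Ce$. By Gronwall's inequality, $|\tilde u-u|+|\tilde P-P|\leq Ce$. Writing $B_\sigma$ and $\tilde B_\sigma$ for the values along the two solutions, we have
\begin{align*}
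\tilde P'-P'&=\eta'(\tilde u)\tilde B_\sigma+\big(\psi'(\tilde u)-\psi'(u)\big)\tilde B_\sigma+\psi'(u)\big(\tilde B_\sigma-B_\sigma\big)\\
&=\eta'(s)B_\sigma(r,0,0)+O(s^2e).
\end{align*}
Integrating from $r_2$ to $r_1$ gives $F_{\tilde\psi}(s)-F_\psi(s)=\gamma\eta'(s)+O(s^2e)$. Finally $|G'|\leq Cs^{n-2}\leq Cs^2$ on $J_s$, so the two values of $G$ differ by $O(s^2e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ex}]
We first solve $D_\psi=0$ to infinite order, and then exactly along a sequence.

\medskip
\textbf{Claim 1:} There is a smooth even function $\psi_\infty=a_n\tau^n+O(\tau^{n+2})$, with $a_n>0$, such that $D_{\psi_\infty}$ vanishes to infinite order at $0$.

\begin{proof}[Proof of Claim 1]
Start with $\psi_{n-2}=0$, for which $D_0=-G=-T^{1-n}s^{n-1}+O(s^{n+1})$. Suppose that $j\geq n$ is even and that $\psi_{j-2}$ is an even polynomial with $D_{\psi_{j-2}}=d_js^{j-1}+O(s^{j+1})$. Set
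\[
\psi_j=\psi_{j-2}+a_j\tau^j,\qquad a_j=-\frac{d_j}{j\gamma}.
\]
By \eqref{diff} we have $D_{\psi_j}=O(s^j)$. Since this function is smooth and odd, in fact $D_{\psi_j}=O(s^{j+1})$, and the induction continues. Note that $a_n=T^{1-n}/(n\gamma)>0$.

By Borel's lemma there is a smooth even function $\psi_\infty$ with Taylor series $\sum a_j\tau^j$. Applying \eqref{diff} to $\psi_j$ and $\psi_\infty$ shows that $D_{\psi_\infty}=O(s^{j+1})$ for every $j$.
\end{proof}

\textbf{Claim 2:} Let $s_k=4^{-k}$. There is a smooth even function $\psi$, with the same Taylor series at $0$ as $\psi_\infty$, such that $D_\psi(s_k)=0$ for all large $k$.

\begin{proof}[Proof of Claim 2]
Choose $b\in C_c^\infty((\frac12,2))$ with $b(y)=y-1$ near $y=1$, and let $\eta_k(\tau)=s_kb(|\tau|/s_k)$. These functions have disjoint supports, and $\eta_k(\tau)=\tau-s_k$ on $J_{s_k}$ for large $k$.

By Claim 1, the numbers $\delta_k=2|D_{\psi_\infty}(s_k)|/\gamma$ decay faster than any power of $s_k$. So for large $k$ and $|\lambda|\leq\delta_k$, the functions $\psi_\infty+\lambda\eta_k$ lie in a fixed class $\mathcal{P}_L$. By \eqref{diff},
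\[
\big|D_{\psi_\infty+\lambda\eta_k}(s_k)-D_{\psi_\infty}(s_k)-\gamma\lambda\big|\leq Cs_k^2|\lambda| .
\]
The intermediate value theorem gives $k_0$ and, for $k\geq k_0$, numbers $|\lambda_k|\leq\delta_k$ with $D_{\psi_\infty+\lambda_k\eta_k}(s_k)=0$.

Set $\psi=\psi_\infty+\sum_{k\geq k_0}\lambda_k\eta_k$. The sum converges in every $C^j$ and vanishes to infinite order at $0$. Since $\psi=\psi_\infty+\lambda_k\eta_k$ on $J_{s_k}$, another application of \eqref{diff} gives $D_\psi(s_k)=0$ for large $k$.
\end{proof}

We have $\psi''=n(n-1)a_n\tau^{n-2}(1+o(1))\geq0$ near $0$, so Lemma \ref{close} provides a convex hypersurface $N$. For large $k$, the solution with $s=s_k$ is positive on $[r_1,r_3]$ by Lemma \ref{compare}. It continues as a half catenoid of waist radius $\eps_k\to0$. It therefore generates an embedded minimal disc whose interior lies in $\{\tau>0\}$ and which meets $\{\tau=0\}$ orthogonally along its boundary. The union of this disc with its reflection is a smooth embedded minimal sphere $M_k\subset N$.

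On the waist we have $|A|=\sqrt{n(n-1)}/\eps_k\to\infty$. Away from the pole $r=0$, the $M_k$ converge smoothly to two copies of the totally geodesic sphere $\{\tau=0\}$, and $\h^n(M_k)\to2\h^n(\Gamma)$. The part of $M_k$ in $\{r\leq r_1\}$ is a piece of a Euclidean catenoid. As the catenoid has finite total curvature and $\int|A|^n$ is scale invariant, $\int_{M_k}|A|^n$ is uniformly bounded. The estimate of Cheng-Tysk \cite{CT}, valid for $n\geq3$,
\[
index(M_k)\leq C(N)\int_{M_k}\big(1+|A|^n\big),
\]
now bounds the index.
\end{proof}

\begin{remark}
The metric constructed here is smooth but not real-analytic. We do not know whether Theorem \ref{ex} holds for some analytic metric.
\end{remark}

\section{Minimal spheres of large area and proofs of the corollaries}\label{last}

\begin{proof}[Proof of Theorem \ref{spheres}]
Let $t$ be the signed distance from the equator $\Sigma=\{x_4=0\}$. Near $\Sigma$ the metric is
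\[
dt^2+f(t)^2(dr^2+\sin^2r\,d\theta^2),\qquad r\in[0,\pi],
\]
where $f(t)=1-\frac12t^4+O(t^6)$ is even and $f'<0$ for $t>0$. The level sets of $t$ form the foliation of Lemma \ref{fol}, with $H=2f'/f$ and $p=3$.

Let $w=f(t)\sin r\leq1$. A curve $(r,t)$, parametrised by arclength for $dt^2+f^2dr^2$, generates a minimal surface of revolution exactly when
\begin{equation}\label{rot}
(w\dot t)^{\cdot}=f'\sin r\,(1+f^2\dot r^2),\qquad (wf^2\dot r)^{\cdot}=f\cos r .
\end{equation}
For small $s>0$ there is a solution $\gamma_s$ leaving the axis $r=0$ orthogonally at height $s$, and it depends smoothly on $s$. Indeed, by the implicit function theorem each small constant is the boundary value of a unique small minimal graph over the disc $\{r\leq1\}\subset\Sigma$. This graph is rotationally symmetric, and its central height has derivative $1$ with respect to the boundary value at $0$.

While $t>0$, the first equation in \eqref{rot} shows that $w\dot t$ decreases strictly from its initial value $0$. Both $w$ and $|\dot t|$ are at least $|w\dot t|$. Hence $\gamma_s$ does not return to either axis, $t$ decreases strictly along it, and it reaches $\{t=0\}$ transversally after finite length. We stop it there. It generates an embedded minimal disc $S_s$ with $\partial S_s\subset\Sigma$ and $\max_{S_s}|t|=s$. Since $n=2$, Proposition \ref{en} implies that
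\begin{equation}\label{large}
\h^2(S_s)\to\infty\qquad\text{as } s\to0 .
\end{equation}

The line $\{r=\pi/2\}$ solves \eqref{rot}, so by uniqueness $\gamma_s$ meets it only transversally. Let $j(s)$ be the number of intersections. They divide $\gamma_s$ into at most $j(s)+1$ arcs. On each arc, the second equation in \eqref{rot} shows that $\dot r$ changes sign at most once, so the total variation of $r$ on the arc is at most $\pi$. Therefore
\[
\h^2(S_s)\leq2\pi\big(s+\pi(j(s)+1)\big),
\]
and $j(s)\to\infty$ as $s\to0$ by \eqref{large}.

The function $j$ is locally constant near any $s$ for which the endpoint of $\gamma_s$ is not $(\pi/2,0)$. So there must be a sequence $s_k\to0$ for which $\gamma_{s_k}$ ends at $(\pi/2,0)$. The map $(r,t)\mapsto(\pi-r,-t)$ is a symmetry of \eqref{rot} which fixes this point and reverses every tangent vector at it. Hence $\gamma_{s_k}$ and its image together form a smooth solution running from one axis to the other, along which $t$ is strictly monotone. This curve generates an embedded minimal sphere of area $2\h^2(S_{s_k})\to\infty$.
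\end{proof}

\begin{proof}[Proof of Corollary \ref{curv}]
Suppose that $M_k\in\M(\Lambda,I)$ and $\sup_{M_k}|A|\to\infty$, and pass to a convergent subsequence. In the first case of Theorem \ref{main} the convergence is smooth by Proposition \ref{comp}. In the second case the $M_k$ are eventually totally geodesic. Either way we have a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{three}]
By Ejiri-Micallef \cite[Theorem 4.3]{EM}, the index of a closed minimal surface in $N$ is bounded in terms of $N$, its area and its genus. For a non-orientable surface we apply this to the orientable double cover, whose index is at least as large. By Chodosh-Ketover-Maximo \cite{CKM}, if $N^3$ has positive scalar curvature then the area of a closed connected embedded minimal surface is bounded in terms of $N$ and its index. Both statements now follow from Corollary \ref{curv}.
\end{proof}

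\end{document}
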